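\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\RE}{\mathsf{RE}}
\newcommand{\coRE}{\mathsf{coRE}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\mq}{\mathrm{q}}
\newcommand{\mqa}{\mathrm{qa}}
\newcommand{\mqc}{\mathrm{qc}}
\newcommand{\Gcr}{G_{\mathrm{cr}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Tr}{\operatorname{Tr}}
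\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Diag}{\operatorname{Diag}}
\newcommand{\df}{\operatorname{def}}

\title{Vector colourings and the quantum Hell--Ne\v{s}et\v{r}il dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the quantum homomorphism problem is $\RE$-complete for every fixed non-bipartite target graph. This holds in both the oracular and the non-oracular setting, and with a constant soundness gap. Since bipartite targets are tractable, it completes the classification. The same reduction gives $\Pi_2$-completeness in the approximate model and $\coRE$-completeness in the commuting-operator model. The proof extracts a measurement from a quantum polymorphism by means of an operator-valued vector colouring of almost minimum dimension. We also show that classical hardness does not imply quantum hardness beyond undirected graphs: there is a digraph whose homomorphism problem is $\NP$-complete and whose quantum homomorphism problem is in $\mathsf P$.
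\end{abstract}

\tableofcontents

\section{Introduction}

In the homomorphism game for graphs $F$ and $G$, a verifier sends a vertex of $F$ to each of two separated players, who reply with vertices of $G$. Equal questions must receive equal answers, and adjacent questions must receive adjacent answers. Classical players can win with certainty exactly when there is a homomorphism $F\to G$, whereas entangled players can sometimes do so when there is none. Their perfect strategies are the \emph{quantum homomorphisms} of Man\v{c}inska and Roberson~\cite{MR}. Such a strategy is \emph{oracular} if the measurements at adjacent vertices commute~\cite{ABSZ}.

Fix the target $G$. Hell and Ne\v{s}et\v{r}il~\cite{HN} proved that the classical problem is in $\mathsf P$ if $G$ is bipartite and is $\NP$-complete otherwise. For bipartite $G$, the quantum problem coincides with the classical one~\cite{MR}. For the other targets, the theorem $\mathsf{MIP}^*=\RE$~\cite{JNVWY} suggests undecidability, and this has been confirmed one family at a time.

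Most of these results rely on the \emph{commutativity gadgets} of Ji~\cite{Ji}, which force two chosen measurements to commute. Harris~\cite{Harris} and Culf and Mastel~\cite{CM} treated $K_3$. Culf, van Dobben de Bruyn, Vernooij, and Zeman~\cite{CDVZ} treated the larger cliques in the oracular setting. Ciardo, Joubert, and Mottet~\cite{CJM} characterised the existence of gadgets through \emph{quantum polymorphisms}, the quantum homomorphisms $G^m\to G$, and settled odd cycles; see~\cite{CDZ} for other quantum models. Ciardo, Hebbeker, Joubert, Krei\ss, and Mottet~\cite{CHJKM} then found a spectral criterion for the existence of gadgets. It gives oracular $\RE$-completeness for the Kneser and $q$-Kneser graphs with $n>2k$, and for complements of Johnson, Grassmann, and Hamming graphs.

Some graphs, however, have no commutativity gadget~\cite{CDVZ,CHJKM}. Culf~\cite{Culf} used polymorphisms to get around this for non-oracular colouring, proving gapped $\RE$-completeness for every $K_n$ with $n\geq3$. Kidmose-Frederiksen and Nielsen~\cite{KN} also proved undecidability for these cliques. The general case was posed in~\cite{CHJKM} for the oracular problem, and is Conjecture~4.1 of~\cite{KN} for the non-oracular one. We resolve both. We also treat the two standard infinite-dimensional models, defined in Section~\ref{subsec:transfer}.

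\begin{theorem}\label{thm:main}
Let $G$ be a finite loopless graph, and consider the problem of deciding whether an input graph has a quantum homomorphism to $G$, either oracular or non-oracular. If $G$ is bipartite, the problem is in $\mathsf P$ in each of the models below. If $G$ is not bipartite, it is
\begin{itemize}
\item $\RE$-complete in the finite-dimensional model;
\item $\Pi_2$-complete in the approximate model;
\item $\coRE$-complete in the commuting-operator model.
\end{itemize}
\end{theorem}

Hardness always refers to computable many-one reductions. In finite dimension it persists under a constant gap. Below, the \emph{defect} of a family of measurements is the probability that the corresponding synchronous strategy loses on a uniformly random edge.

\begin{theorem}\label{thm:gap}
For every non-bipartite graph $G$ there is $\varepsilon>0$ such that it is $\RE$-hard to distinguish between the following cases for an input graph $F$:
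\begin{itemize}
\item $F$ has a finite-dimensional oracular quantum homomorphism to $G$;
\item every finite-dimensional quantum function from $V(F)$ to $V(G)$ has defect at least $\varepsilon$.
\end{itemize}
\end{theorem}

Our proof is spectral, and starts from the vector chromatic number of Karger, Motwani, and Sudan~\cite{KMS}. The criterion of~\cite{CHJKM} asks for a semidefinite bound to equal the independence number, which happens only for special graphs. We need only that a semidefinite program and its dual have the same value, which is true for every graph. The resulting equality is too weak to make quantum polymorphisms commute, but it suffices to read off from each of them a measurement on its set of coordinates.

Several ingredients have precedents. Alon, Dinur, Friedgut, and Sudakov~\cite{ADFS} used equality in an eigenvalue bound to show that functions on a graph power have degree one. Godsil, Roberson, Rooney, \v{S}\'amal, and Varvitsiotis~\cite{GRRSV} described the optimal vector colourings of products by complementary slackness. The operator-valued equality analysis, and the splitting of bilinear identities along coordinates, have counterparts in~\cite{CHJKM}. Kun and Szegedy~\cite{KS} gave a different analytic proof of the classical dichotomy. Our main new steps are an orthogonality relation between the coordinates of a polymorphism and the use of operator-valued colourings of almost minimum dimension.

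One might hope that every $\NP$-complete constraint satisfaction problem becomes undecidable with entanglement. Culf and Mastel~\cite{CM} proved this for large classes of templates, including all Boolean ones, and left the others open. It is false already for digraphs.

\begin{theorem}\label{thm:digraph}
There is a finite acyclic digraph $D$ whose homomorphism problem is $\NP$-complete and whose quantum homomorphism problem is in $\mathsf P$, in all three models, oracular or not.
\end{theorem}

Section~\ref{sec:overview} sets up the method and states the main lemmas. The later sections contain the proofs.

\section{Overview of results and techniques}\label{sec:overview}

Graphs are finite, undirected, and loopless, and $x\sim y$ denotes adjacency. An \emph{arc} of a graph is an ordered pair of adjacent vertices. For a finite set $L$, the power $G^L$ has vertex set $V(G)^L$, with $x\sim y$ if $x_i\sim y_i$ for all $i\in L$. We write $[m]=\{1,\dots,m\}$ and $G^m=G^{[m]}$.

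\subsection{A reduction from 3-colouring}\label{subsec:transfer}

A \emph{tracial algebra} is a von Neumann algebra $M$ with a faithful normal tracial state $\tau$. The main example is $\Mat_n(\C)$ with the normalised trace. We call $M$ \emph{embeddable} if each of its countably generated subalgebras has a trace-preserving embedding into an ultraproduct of matrix algebras. A \emph{PVM} is a finite family of projectors with sum $1$.

\begin{definition}
A \emph{quantum function} from $V(F)$ to $V(G)$ over $M$ consists of a PVM $(Q_{x,c})_{c\in V(G)}$ in $M$ for each $x\in V(F)$. It is a \emph{homomorphism over $M$} if
\[
Q_{x,c}Q_{y,c'}=0\qquad\text{whenever }x\sim y\text{ and }c\not\sim c'.
\]
It is \emph{oracular} if, in addition, the PVMs of adjacent vertices commute.
\end{definition}

The \emph{finite-dimensional}, \emph{approximate}, and \emph{commuting-operator} models allow, respectively, finite-dimensional, embeddable, and arbitrary tracial algebras. We write $F\to_{\mq}G$, $F\to_{\mqa}G$, and $F\to_{\mqc}G$ for the existence of a homomorphism, not necessarily oracular, in these models. They correspond to perfect strategies for the game in the correlation sets $C_{\mq}$, $C_{\mqa}$, and $C_{\mqc}$~\cite{PSSTW,KPS}.

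Given a probability distribution $\rho$ on the edges of $F$, the \emph{defect} of a quantum function is
\[
\df_\rho(Q)=\E_{xy\sim\rho}\sum_{c\not\sim c'}\tau(Q_{x,c}Q_{y,c'}).
\]
When no distribution is specified, it is uniform. For projectors $P,P'$ we have $\tau(PP')=\tau((PP')^*PP')$, which is nonnegative and vanishes only if $PP'=0$. So, if $\rho$ has full support, the homomorphisms are the quantum functions of defect zero.

Theorem~\ref{thm:main} follows from known results on $K_3$ and the following reduction.

\begin{theorem}\label{thm:transfer}
Let $G$ be a non-bipartite graph. From a graph $\Gamma$ one can compute in polynomial time a graph $F_G(\Gamma)$ with the following properties.
\begin{enumerate}
\item[(i)] If $\Gamma$ has a homomorphism to $K_3$ over $M$, then $F_G(\Gamma)$ has an oracular homomorphism to $G$ over $M$.
\item[(ii)] For $t\in\{\mqa,\mqc\}$, if $F_G(\Gamma)\to_tG$ then $\Gamma\to_tK_3$.
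\end{enumerate}
\end{theorem}

The graph $F_G(\Gamma)$ is a version of the usual long-code construction (see~\cite{BBKO}), in which every vertex and edge of $\Gamma$ is replaced by a power of $G$. The work lies in (ii).

\subsection{Critical distributions}

Until Section~\ref{sec:digraph}, $G$ is a fixed non-bipartite graph unless stated otherwise. Let $\kappa$ be the largest number for which there are real unit vectors $(p_a)_{a\in V(G)}$ with
\[
\langle p_a,p_b\rangle\leq-\kappa\qquad\text{whenever }a\sim b.
\]
Thus $1+1/\kappa$ is the vector chromatic number of $G$. A regular simplex shows that $\kappa>0$. If $\kappa$ were $1$, adjacent vertices would have opposite vectors, which is impossible on an odd cycle. Hence
\[
0<\kappa<1.
\]

\begin{definition}
A symmetric probability distribution $\nu$ on the arcs of $G$, with marginal $\mu$, is \emph{critical} if
\begin{equation}\label{eq:critical}
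\sum_{a,b}\nu(a,b)\varphi(a)\varphi(b)\geq-\kappa\sum_a\mu(a)\varphi(a)^2
\qquad\text{for all }\varphi\colon V(G)\to\R.
\end{equation}
The \emph{critical subgraph} $\Gcr$ consists of the edges that lie in the support of some critical distribution, together with their endpoints.
\end{definition}

Critical distributions exist by duality (Lemma~\ref{lem:duality}). Every component $B$ of $\Gcr$ carries one whose support is exactly the set of arcs of $B$. We fix such a distribution for each $B$ and let $T$ be the transition operator of the associated random walk. Quantum polymorphisms push critical distributions forward to critical distributions, which gives the first lemma.

\begin{lemma}\label{lem:pushforward}
Let $B$ be a component of $\Gcr$, and let $Q\colon B^m\to G$ be a homomorphism over a tracial algebra. If $x\sim y$ in $B^m$ and $cc'$ is not an edge of $\Gcr$, then $Q_{x,c}Q_{y,c'}=0$.
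\end{lemma}

\subsection{Tight colourings and their dimension}

We regard the elements of $M^d$ as columns, so that $V^*W\in M$ and $VW^*\in\Mat_d(M)$ for $V,W\in M^d$. Let $\ran V\in\Mat_d(M)$ be the projector onto the closure of the range of $V$, that is, the support of $VV^*$. For $A\in\Mat_d(M)$, put $\Tr A=\sum_k\tau(A_{kk})$.

\begin{definition}
A \emph{tight colouring} of a graph $F$ over $M$ is a map $U\colon V(F)\to M^d$, for some $d\geq1$, such that
\[
U(x)^*U(x)=1\quad\text{for all }x,\qquad U(x)^*U(y)=-\kappa\cdot1\quad\text{whenever }x\sim y.
\]
Its \emph{span} is the projector $s(U)=\bigvee_x\ran U(x)$, and its \emph{dimension} is $\dim U=\Tr s(U)$.
\end{definition}

Each $U(x)U(x)^*$ is a projector of trace $1$, so $\dim U\geq1$. Over $M=\C$, the dimension is that of the linear span of the vectors. The next lemma is the core of the proof.

\begin{lemma}\label{lem:splitting}
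Let $B$ be a component of $\Gcr$, and let $U\colon V(B)^m\to M^d$ be a tight colouring of $B^m$. There are unique maps $g_1,\dots,g_m\colon V(B)\to M^d$ such that
\[
U(x)=\sum_{i=1}^mg_i(x_i)\qquad\text{and}\qquad Tg_i=-\kappa g_i.
\]
Moreover, $g_i(a)^*g_j(b)=0$ for all $i\neq j$ and all $a,b\in V(B)$.
\end{lemma}

The ranges of $g_1,\dots,g_m$ are therefore mutually orthogonal. We use them as the outcomes of a measurement that selects a coordinate.

To apply this, we compose a quantum homomorphism with a tight colouring $u$ of a component of $\Gcr$. The resulting ranges lie in the span of $u$ (tensored with the identity), but they need not fill it, so the measurement may be incomplete. They do, however, cover the span of the diagonal $a\mapsto U(a,\dots,a)$, which is itself a tight colouring of $B$. We choose $B$ to be a component whose tight colourings need the most dimensions, and $u$ to have almost minimum dimension. Then the diagonal fills almost all of the available space, and the measurement is almost complete. A limit gives Theorem~\ref{thm:transfer}(ii), and a second limiting argument gives the constant gap.

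\subsection{Outlook}

The digraph in Theorem~\ref{thm:digraph} has sources and sinks. For digraphs with neither, Barto, Kozik, and Niven~\cite{BKN} proved that the classical problem is $\NP$-complete unless the core is a disjoint union of directed cycles. Our argument uses that $T$ is self-adjoint, and does not cover this case.

\begin{question}
Let $D$ be a digraph without sources or sinks whose core is not a disjoint union of directed cycles. Is the quantum homomorphism problem for $D$ undecidable?
\end{question}

We do not know whether Theorem~\ref{thm:transfer}(ii) holds for $t=\mq$, since the minimum dimension might not be attained over a finite-dimensional algebra. The gap in the known hardness result for $K_3$ makes this unnecessary for Theorem~\ref{thm:main}. We also leave open the other problem raised in~\cite{CHJKM}, that of describing the graphs with commutativity gadgets.

\section{Preliminaries on tracial algebras and 3-colouring}\label{sec:prelim}

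Tensor products are those of von Neumann algebras, with the product trace. A \emph{corner} of $M$ is an algebra $EME$, for a nonzero projector $E$, with the trace $\tau/\tau(E)$. Given tracial algebras $M_n$ and a free ultrafilter $\omega$ on $\mathbb N$, the \emph{ultraproduct} $\prod_\omega M_n$ consists of the norm-bounded sequences $(A_n)$, modulo those with $\lim_\omega\tau(A_n^*A_n)=0$. Its trace is $\lim_\omega\tau(A_n)$. We use two standard facts; see~\cite{CL,KPS}.
\begin{enumerate}
\item[(F1)] Finite-dimensional tracial algebras are embeddable. The class of embeddable algebras is closed under tensor products, corners, and ultraproducts, as is the class of all tracial algebras.
\item[(F2)] Every PVM in $\prod_\omega M_n$ is represented by a sequence of PVMs in the algebras $M_n$.
\end{enumerate}
By (F2), the defect of a quantum function over an embeddable algebra is a limit of defects of finite-dimensional ones.

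Our source of hardness is the following.

\begin{theorem}[\cite{CM,Harris,MNY,Slofstra}]\label{thm:K3}
\leavevmode
\begin{enumerate}
\item[(a)] There are a constant $\delta_0>0$ and a computable map from Turing machines to pairs $(\Gamma,\rho)$, where $\rho$ is a rational distribution on the edges of the graph $\Gamma$, with the following property. If the machine halts, then $\Gamma\to_{\mq}K_3$. Otherwise, every finite-dimensional quantum function $P$ from $V(\Gamma)$ to $V(K_3)$ has $\df_\rho(P)\geq\delta_0$.
\item[(b)] Deciding $\Gamma\to_{\mqa}K_3$ is $\Pi_2$-hard, and deciding $\Gamma\to_{\mqc}K_3$ is $\coRE$-hard.
\end{enumerate}
\end{theorem}

Part (a) is the theorem of Culf and Mastel~\cite{CM} on the 3-colouring game, with the succinct instance written out. For (b), Harris~\cite{Harris} computes from any synchronous game a graph that is 3-colourable in a given model exactly when the game has a perfect strategy in that model. The two hardness statements for synchronous games are proved by Mousavi, Nezhadi, and Yuen~\cite{MNY}; $\coRE$-hardness was first shown by Slofstra~\cite{Slofstra}.

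We also recall that every homomorphism to $K_3$ is oracular.

\begin{lemma}\label{lem:K3-oracular}
Let $(P_c)_{c\in[3]}$ and $(P'_c)_{c\in[3]}$ be PVMs with $P_cP'_c=0$ for all $c$. Then they commute.
\end{lemma}

\begin{proof}
We have $P_1P'_2P_2=0$ and $P_1P'_2P_3=P_1(1-P'_1-P'_3)P_3=0$. Hence $P_1P'_2=P_1P'_2P_1$ is self-adjoint, so $P_1$ and $P_2'$ commute. The other pairs of distinct colours are symmetric.
\end{proof}

\section{Tight colourings of powers}\label{sec:tight}

\subsection{Duality and the spectrum of a power}

The first lemma is the standard duality for the vector chromatic number; compare~\cite{GRRSV}.

\begin{lemma}\label{lem:duality}
The graph $\Gcr$ is nonempty. Each of its components $B$ has a tight colouring over $\C$, and there is a critical distribution whose support is the set of arcs of $B$.
\end{lemma}

\begin{proof}
The number $\kappa$ is the maximum of $t$ over real matrices $K\succeq0$ with $K_{aa}=1$ for all $a$ and $K_{ab}\leq-t$ for all $a\sim b$. This program is strictly feasible, at $K=I$ and $t=-1$. By strong duality there are a symmetric distribution $\nu$ on the arcs, viewed as a matrix, and a vector $y$ such that
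\[
\nu+\Diag(y)\succeq0,\qquad\sum_ay_a=\kappa.
\]
For an optimal $K$,
\[
0\leq\langle\nu+\Diag(y),K\rangle=\sum_{a,b}\nu(a,b)K_{ab}+\kappa\leq0.
\]
Therefore $K_{ab}=-\kappa$ on the support of $\nu$, and $(\nu+\Diag(y))K=0$. The diagonal entries of this product give $y_a=\kappa\mu(a)$. So $\nu$ is critical.

Condition~\eqref{eq:critical} is linear in $\nu$. Averaging finitely many critical distributions thus gives one whose support is the set of all arcs of $\Gcr$. Its conditioning on a component $B$ is again critical, as one sees by applying~\eqref{eq:critical} to functions that vanish outside $B$.

Finally, let $(p_a)$ be unit vectors attaining $\kappa$, and let $\nu$ be any critical distribution. Summing~\eqref{eq:critical} over the coordinates of $p$ gives $\sum_{a,b}\nu(a,b)\langle p_a,p_b\rangle\geq-\kappa$. Hence $\langle p_a,p_b\rangle=-\kappa$ on the support of $\nu$, and $p$ restricts to a tight colouring of $B$.
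\end{proof}

For the rest of this section, $B$ is a component of $\Gcr$, $\nu$ is its fixed critical distribution, $\mu$ is the marginal, and
\[
(Tg)(a)=\sum_b\frac{\nu(a,b)}{\mu(a)}\,g(b).
\]
The operator $T$ is self-adjoint on $L^2(\mu)$. Its spectrum lies in $[-\kappa,1]$ by~\eqref{eq:critical}, and the eigenvalue $1$ is simple because $B$ is connected. Since $-1$ is not an eigenvalue, $B$ is not bipartite. In particular, every power of $B$ is connected. The distribution $\nu^m$, under which the pairs $(x_i,y_i)$ are independent with law $\nu$, is supported on exactly the arcs of $B^m$.

\begin{lemma}\label{lem:spectrum}
Let $\Phi$ be a map from $V(B)^m$ to a Hilbert space. Then
\[
\E_{(x,y)\sim\nu^m}\langle\Phi(x),\Phi(y)\rangle\geq-\kappa\,\E_{x\sim\mu^m}\|\Phi(x)\|^2.
\]
If equality holds, then $T^{\otimes m}\Phi=-\kappa\Phi$ and $\Phi(x)=\sum_ig_i(x_i)$ with $Tg_i=-\kappa g_i$. Each $g_i$ has mean zero, and $g_i(a)=\E[\Phi(x)\mid x_i=a]$.
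\end{lemma}

\begin{proof}
The left side is $\langle\Phi,T^{\otimes m}\Phi\rangle$. Expand $\Phi$ in tensor products of eigenfunctions of $T$. The eigenvalues of $T^{\otimes m}$ are products of $m$ eigenvalues of $T$. A negative product has a factor in $[-\kappa,0)$, and its other factors have absolute value at most $1$. It is therefore at least $-\kappa$. Since $\kappa<1$, it equals $-\kappa$ only if one factor is $-\kappa$ and all the others are $1$. The eigenfunctions for $1$ are the constants, which gives the stated form of $\Phi$. Each $g_i$ is orthogonal to the constants, and the formula for $g_i$ follows.
\end{proof}

We apply this to the completions of $M$ and $M^d$ under the inner product $\langle V,W\rangle=\tau(V^*W)$.

\begin{proof}[Proof of Lemma~\ref{lem:pushforward}]
Define
\[
\nu'(c,c')=\E_{(x,y)\sim\nu^m}\,\tau(Q_{x,c}Q_{y,c'}).
\]
This is a symmetric probability distribution on the arcs of $G$, with marginal $\mu'(c)=\E_x\,\tau(Q_{x,c})$. Given $\varphi\colon V(G)\to\R$, put $\Phi(x)=\sum_c\varphi(c)Q_{x,c}$. By Lemma~\ref{lem:spectrum},
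\[
\sum_{c,c'}\nu'(c,c')\varphi(c)\varphi(c')=\E\,\tau(\Phi(x)\Phi(y))\geq-\kappa\,\E\,\tau(\Phi(x)^2)=-\kappa\sum_c\mu'(c)\varphi(c)^2.
\]
So $\nu'$ is critical, and $\nu'(c,c')=0$ unless $cc'$ is an edge of $\Gcr$. In that event every term $\tau(Q_{x,c}Q_{y,c'})$ with $x\sim y$ vanishes, and hence so does $Q_{x,c}Q_{y,c'}$.
\end{proof}

\subsection{Orthogonality of the coordinates}

\begin{proof}[Proof of Lemma~\ref{lem:splitting}]
A tight colouring attains equality in Lemma~\ref{lem:spectrum}. This gives the existence and uniqueness of the $g_i$, which take values in $M^d$ because they are averages of values of $U$. For every arc $(x,y)$ of $B^m$,
\begin{equation}\label{eq:edge}
\sum_{k,l}g_k(x_k)^*g_l(y_l)=-\kappa\cdot1.
\end{equation}
Fix $i\neq j$ and put $Z(a,b)=g_i(a)^*g_j(b)$. Take the expectation of~\eqref{eq:edge} under $\nu^m$, conditioned on $x_i=a$ and $y_j=b$. The pairs $(x_k,y_k)$ remain independent, and
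\[
\E\,g_i(x_i)=g_i(a),\quad\E\,g_i(y_i)=-\kappa g_i(a),\quad\E\,g_j(x_j)=-\kappa g_j(b),\quad\E\,g_j(y_j)=g_j(b).
\]
For $k\notin\{i,j\}$, both $g_k(x_k)$ and $g_k(y_k)$ have expectation zero. Thus, among the terms with $k\neq l$, only two survive: $(k,l)=(i,j)$ contributes $Z(a,b)$, and $(k,l)=(j,i)$ contributes $\kappa^2Z(a,b)^*$. Each term with $k=l$ depends on at most one of $a$ and $b$. Hence
\[
Z(a,b)+\kappa^2Z(a,b)^*=\alpha(a)+\beta(b)
\]
for some maps $\alpha,\beta\colon V(B)\to M$.

The left side has $\mu$-mean zero in each variable separately. Averaging over $b$ shows that $\alpha$ is constant, averaging over $a$ shows that $\beta$ is constant, and the two constants add up to zero. So $Z=-\kappa^2Z^*$. Taking adjoints and substituting gives $Z=\kappa^4Z$. Since $0<\kappa<1$, we conclude that $Z=0$.
\end{proof}

For a tight colouring $U$ of $B^L$, with summands $(g_i)_{i\in L}$, define
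\[
P_i(U)=\bigvee_{a\in V(B)}\ran g_i(a)\in\Mat_d(M).
\]
For a map $\pi\colon L\to L'$, the map $x\mapsto x\circ\pi$ is a homomorphism $B^{L'}\to B^L$. So $U^\pi(x)=U(x\circ\pi)$ is a tight colouring of $B^{L'}$.

\begin{corollary}\label{cor:projectors}
The projectors $P_i(U)$, for $i\in L$, are mutually orthogonal and lie below $s(U)$. If $|L|=1$, the single projector is $s(U)$. For every $\pi\colon L\to L'$ and $j\in L'$,
\begin{equation}\label{eq:minor}
P_j(U^\pi)\leq\sum_{i\in\pi^{-1}(j)}P_i(U).
\end{equation}
\end{corollary}

\begin{proof}
If $V^*W=0$, then $V$ and $W$ have orthogonal ranges, so orthogonality follows from Lemma~\ref{lem:splitting}. Each $g_i(a)$ is an average of values of $U$, so its range lies in $s(U)$. If $|L|=1$, the only summand is $U$. Finally, by uniqueness, the $j$-th summand of $U^\pi$ is $\sum_{i\in\pi^{-1}(j)}g_i$. The range of each of its values lies in the right side of~\eqref{eq:minor}.
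\end{proof}

\section{The dichotomy}\label{sec:reduction}

\subsection{The construction and its completeness}

Let $\Gamma$ be a graph. Its \emph{nodes} are its vertices, its edges, and an additional \emph{root} $o$. Each node $z$ has a set of labels $L_z$:
\begin{itemize}
\item the root has a single label;
\item a vertex $v$ has $L_v=[3]$;
\item an edge $e$ has as labels the six injective maps $\lambda\colon e\to[3]$.
\end{itemize}
An \emph{arrow} from $z$ to $z'$ is one of the following maps $\pi\colon L_z\to L_{z'}$: the map $\lambda\mapsto\lambda(v)$ from an edge $e$ to an endpoint $v$, or the constant map from a vertex to the root.

The graph $F_G(\Gamma)$ is built from disjoint copies of the powers $G^{L_z}$, one for each node. We call these copies \emph{clouds}. For each arrow $\pi\colon L_z\to L_{z'}$, we add a \emph{cross edge} between $y\in G^{L_z}$ and $x\in G^{L_{z'}}$ whenever $y\sim x\circ\pi$ in $G^{L_z}$. The size of $F_G(\Gamma)$ is linear in that of $\Gamma$. If $B$ is a subgraph of $G$, then $F_B(\Gamma)$ is a subgraph of $F_G(\Gamma)$.

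\begin{proof}[Proof of Theorem~\ref{thm:transfer}(i)]
Let $P\colon\Gamma\to K_3$ be a homomorphism over $M$. Assign to each node $z$ a PVM $(R_{z,\lambda})_{\lambda\in L_z}$ as follows. The root gets the trivial PVM, a vertex $v$ gets $R_{v,c}=P_{v,c}$, and an edge $e=vv'$ gets $R_{e,\lambda}=P_{v,\lambda(v)}P_{v',\lambda(v')}$. The last family is a PVM by Lemma~\ref{lem:K3-oracular}. For every arrow $\pi\colon L_z\to L_{z'}$ we have $R_{z',\lambda'}=\sum_{\pi(\lambda)=\lambda'}R_{z,\lambda}$.

For $x$ in the cloud of $z$, put
\[
Q_{x,c}=\sum_{\lambda\in L_z:\,x_\lambda=c}R_{z,\lambda}.
\]
If $x\sim y$ in this cloud, their PVMs commute. Moreover, $Q_{x,c}Q_{y,c'}$ is the sum of the $R_{z,\lambda}$ with $(x_\lambda,y_\lambda)=(c,c')$, which is empty unless $c\sim c'$. For an arrow $\pi$, the vertices $x$ and $x\circ\pi$ receive the same PVM, so the conditions also hold on cross edges.
\end{proof}

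\subsection{Soundness}

Let $\cC$ be either the class of embeddable algebras or the class of all tracial algebras. For a component $B'$ of $\Gcr$, define
\[
\Delta(B')=\inf\{\dim u\mid u\text{ is a tight colouring of }B'\text{ over an algebra in }\cC\}.
\]
By Lemma~\ref{lem:duality}, $1\leq\Delta(B')<\infty$. Fix a component $B$ for which $\Delta(B)$ is largest.

\begin{proposition}\label{prop:soundness}
Let $Q\colon F_G(\Gamma)\to G$ be a homomorphism over $M\in\cC$, and let $\delta>0$. There are an algebra $A\in\cC$ and PVMs $(\widehat P_{v,c})_{c\in[3]}$ in $A$, for $v\in V(\Gamma)$, such that
\[
\sum_{c\in[3]}\tau_A(\widehat P_{v,c}\widehat P_{v',c})\leq2\delta\qquad\text{for every edge }vv'\text{ of }\Gamma.
\]
\end{proposition}

\begin{proof}
We use only the restriction of $Q$ to $F=F_B(\Gamma)$. This graph is connected, because its clouds are connected and every node is linked to the root by arrows.

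For an arrow $\pi\colon L_z\to L_{z'}$ and a vertex $x\in B^{L_{z'}}$, let $h_{\pi,x}\colon B^{L_z}\to F$ send $x\circ\pi$ to $x$ and every other vertex to itself. By the definition of the cross edges, $h_{\pi,x}$ is a homomorphism, and every cross edge is the image of an edge under some $h_{\pi,x}$.

\medskip\noindent\emph{Step 1: passing to one component.}
Apply Lemma~\ref{lem:pushforward} to the restrictions of $Q$ to the clouds and to its pullbacks along the maps $h_{\pi,x}$. We find that, for every edge $xy$ of $F$,
\begin{equation}\label{eq:into-critical}
Q_{x,c}Q_{y,c'}=0\qquad\text{unless }cc'\text{ is an edge of }\Gcr.
\end{equation}
Summing over $c'$ gives $Q_{x,c}=0$ for $c\notin V(\Gcr)$.

For a component $B'$ of $\Gcr$, put $E_x=\sum_{c\in V(B')}Q_{x,c}$. If $x\sim y$, then~\eqref{eq:into-critical} gives $E_x(1-E_y)=0=(1-E_x)E_y$, so $E_x=E_y$. As $F$ is connected, $E_x$ is a projector $E$ independent of $x$. These projectors sum to $1$ over the components, so we can choose $B'$ with $E\neq0$. The operators $Q_{x,c}$ with $c\in V(B')$ then form a homomorphism $F\to B'$ over the corner $M'=EME$.

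\medskip\noindent\emph{Step 2: a tight colouring of $F$.}
Choose a tight colouring $u\colon V(B')\to N^d$, with $N\in\cC$, such that
\[
\dim u\leq\Delta(B')+\delta\leq\Delta(B)+\delta.
\]
Define
\[
U(x)=\sum_{c\in V(B')}u(c)\otimes Q_{x,c}\in(N\otimes M')^d,\qquad S=s(u)\otimes E\in\Mat_d(N\otimes M').
\]
Then
\[
U(x)^*U(y)=\sum_{c,c'\in V(B')}u(c)^*u(c')\otimes Q_{x,c}Q_{y,c'}.
\]
If $x=y$, only the terms with $c=c'$ survive, and the sum is the unit of $N\otimes M'$. If $x\sim y$, only the terms with $cc'\in E(B')$ survive, and the sum is $-\kappa$ times the unit. Thus $U$ is a tight colouring of $F$. It satisfies $s(U)\leq S$, and $\Tr S=\dim u$.

Let $U_z$ be the restriction of $U$ to the cloud of $z$. We claim that
\begin{equation}\label{eq:consistent}
U_{z'}=U_z^\pi\qquad\text{for every arrow }\pi\colon L_z\to L_{z'}.
\end{equation}
Indeed, fix $x\in B^{L_{z'}}$. Both $U_z$ and $U\circ h_{\pi,x}$ are tight colourings of $B^{L_z}$. By Lemma~\ref{lem:spectrum}, the value of each at $x\circ\pi$ is $-1/\kappa$ times the same weighted average of its values at the neighbours of $x\circ\pi$. The two colourings agree at these neighbours. Hence $U_z(x\circ\pi)=U(x)$, as claimed.

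\medskip\noindent\emph{Step 3: a partial 3-colouring of $\Gamma$.}
For a vertex $v$ of $\Gamma$ and $c\in[3]$, put $P_{v,c}=P_c(U_v)$. By Corollary~\ref{cor:projectors}, these three projectors are mutually orthogonal and lie below $S$. For an edge $e=vv'$, equations~\eqref{eq:minor} and~\eqref{eq:consistent} give
\[
P_{v,c}\leq\sum_{\lambda(v)=c}P_\lambda(U_e),\qquad P_{v',c}\leq\sum_{\lambda(v')=c}P_\lambda(U_e).
\]
No label $\lambda\in L_e$ occurs in both sums, so
\begin{equation}\label{eq:proper}
P_{v,c}P_{v',c}=0.
\end{equation}
For the arrow from $v$ to the root, the same equations give $s(U_o)\leq\sum_cP_{v,c}$. Now $U_o$ is a tight colouring of $B$ over $N\otimes M'$, which belongs to $\cC$ by (F1). Therefore
\begin{equation}\label{eq:coverage}
\Tr\sum_cP_{v,c}\geq\dim U_o\geq\Delta(B)\geq\Tr S-\delta.
\end{equation}

\medskip\noindent\emph{Step 4: completing the measurements.}
Let $A=S\Mat_d(N\otimes M')S$, with the trace $\tau_A=\Tr/\Tr S$. It belongs to $\cC$ by (F1). Since $\Tr S\geq1$, inequality~\eqref{eq:coverage} shows that the projector $r_v=S-\sum_cP_{v,c}$ has $\tau_A(r_v)\leq\delta$. Put $\widehat P_{v,1}=P_{v,1}+r_v$, and $\widehat P_{v,c}=P_{v,c}$ for $c=2,3$. These form a PVM in $A$. By~\eqref{eq:proper}, for every edge $vv'$,
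\[
\sum_c\tau_A(\widehat P_{v,c}\widehat P_{v',c})=\tau_A(r_v\widehat P_{v',1})+\tau_A(P_{v,1}r_{v'})\leq2\delta.\qedhere
\]
\end{proof}

The next observation is needed only for the gap in Section~\ref{sec:gap}.

\begin{observation}\label{obs:local}
The construction is local. The projector $E$ is a sum of projectors attached to a vertex in the root cloud. Once $B'$ and $u$ are chosen, $\widehat P_v$ is obtained from $u$ and the projectors in the cloud of $v$, by a rule that does not depend on $v$. The rule uses only algebraic operations, supports, and joins. These operations preserve von Neumann subalgebras and commute with automorphisms.
\end{observation}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}(ii)]
Take the class $\cC$ corresponding to $t$, and apply Proposition~\ref{prop:soundness} with $\delta=1/n$ for every $n\geq1$. The ultraproduct of the resulting algebras belongs to $\cC$. The resulting sequences of PVMs define PVMs in it with $\tau(\widehat P_{v,c}\widehat P_{v',c})=0$ for all edges $vv'$ and colours $c$. This is a homomorphism $\Gamma\to K_3$.
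\end{proof}

\subsection{Proving Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $G$ is bipartite; we recall the argument of~\cite{MR}. The case of an edgeless $G$ is trivial. Otherwise, every bipartite $F$ maps to $G$ classically. Conversely, given a homomorphism $Q\colon F\to G$ over $M$, let $E_x$ be the sum of the $Q_{x,c}$ over one side of the bipartition. If $x\sim y$, then $E_xE_y=0=(1-E_x)(1-E_y)$, so $E_y=1-E_x$. No projector equals its complement, so $F$ has no odd cycle. The problem is thus to test bipartiteness.

Now let $G$ be non-bipartite. For $t\in\{\mqa,\mqc\}$, Theorem~\ref{thm:transfer} shows that $\Gamma\to_tK_3$ is equivalent to $F_G(\Gamma)\to_tG$, and also to the oracular version of the latter. Hardness follows from Theorem~\ref{thm:K3}(b).

For the finite-dimensional model, take $\Gamma$ from Theorem~\ref{thm:K3}(a). If the machine halts, then $F_G(\Gamma)$ has a finite-dimensional oracular homomorphism to $G$. If it does not halt, then $\Gamma\not\to_{\mqa}K_3$ by (F2). Hence $F_G(\Gamma)\not\to_{\mqa}G$, and in particular $F_G(\Gamma)\not\to_{\mq}G$. This proves $\RE$-hardness in both settings.

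The upper bounds are standard, and use the decidability of the theory of the reals. In each case the relations in question include the commutation relations if the setting is oracular.
\begin{itemize}
\item Existence of a homomorphism over $\Mat_n(\C)$ is decidable for each $n$. This gives membership in $\RE$.
\item By (F2), a homomorphism exists in the approximate model exactly when, for every $k$, there is an $n$ such that some quantum function over $\Mat_n(\C)$ satisfies all relations up to $1/k$ in the norm $\tau(X^*X)^{1/2}$. This is a $\Pi_2$ statement.
\item For each $k$, one can decide whether there is a normalised linear functional on the words of length at most $2k$ in the $Q_{x,c}$ that is tracial, is nonnegative on Hermitian squares, and respects the relations. If there is one for every $k$, a limit point is a tracial state, and its GNS representation gives a homomorphism. The converse is clear. This gives membership in $\coRE$; compare~\cite{PSSTW}.\qedhere
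\end{itemize}
\end{proof}

\section{A constant soundness gap}\label{sec:gap}

In this section, $\cC$ is the class of embeddable algebras. Let $\rho$ be a distribution on the edges of $\Gamma$. After deleting edges of weight zero and isolated vertices, we may assume that there are none. Each edge $e$ of $\Gamma$ determines a subgraph $F_G(e)\cong F_G(K_2)$ of $F_G(\Gamma)$, and these subgraphs cover all edges. Let $\widehat\rho$ be the distribution that samples $e\sim\rho$ and then a uniformly random edge of $F_G(e)$.

\begin{proposition}\label{prop:robust}
For every $\delta>0$ there is $\varepsilon>0$ such that the following holds for all $(\Gamma,\rho)$. If some finite-dimensional quantum function $Q$ from $V(F_G(\Gamma))$ to $V(G)$ has $\df_{\widehat\rho}(Q)<\varepsilon$, then some quantum function $P$ from $V(\Gamma)$ to $V(K_3)$ over an embeddable algebra has $\df_\rho(P)<3\delta$.
\end{proposition}

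\begin{proof}
Suppose not. Then there are pairs $(\Gamma_n,\rho_n)$ for which the conclusion fails, and quantum functions $Q^n$ over finite-dimensional algebras $M_n$ whose defects tend to $0$. We combine all edges of $\Gamma_n$ into a single one and pass to the limit.

Give the arcs of $\Gamma_n$ the symmetric distribution induced by $\rho_n$. Let $\mathcal M_n$ be the algebra of $M_n$-valued functions on the arcs, with the averaged trace. Let $\mathcal N_n\subseteq\mathcal M_n$ consist of the functions of $(v,v')$ that depend only on $v$, and identify $M_n$ with the constant functions. Reversing the arcs defines a trace-preserving automorphism $\theta_n$ of $\mathcal M_n$ that fixes $M_n$ pointwise. Denote the ultraproducts of these objects by $M\subseteq\mathcal N\subseteq\mathcal M$ and $\theta$. The algebra $\mathcal M$ is embeddable by (F1).

Let $K_2$ have vertices $1$ and $2$. An arc $(v,v')$ gives an embedding $\iota_{v,v'}\colon F_G(K_2)\to F_G(\Gamma_n)$, induced by $1\mapsto v$ and $2\mapsto v'$. Define a quantum function on $F_G(K_2)$ over $\mathcal M_n$ by
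\[
\widetilde Q^n_{x,c}(v,v')=Q^n_{\iota_{v,v'}(x),c}.
\]
Its uniform defect equals $\df_{\widehat\rho_n}(Q^n)$. So these quantum functions define a homomorphism $Q\colon F_G(K_2)\to G$ over $\mathcal M$. The projectors of the root cloud lie in $M$, those of the cloud of $1$ lie in $\mathcal N$, and $\theta$ maps the latter to the corresponding projectors of the cloud of $2$.

Apply Proposition~\ref{prop:soundness} to $Q$, and keep the notation $E,u,N,S$ from its proof. By Observation~\ref{obs:local}, $E\in M$, the PVM $\widehat P_1$ lies in $S\Mat_d(N\otimes\mathcal N)S$, and $\widehat P_2$ is its image under $\mathrm{id}\otimes\theta$.

By (F2), represent $E$ by projectors $E_n\in M_n$, and put $S_n=s(u)\otimes E_n$. Since $\lim_\omega\tau(E_n)=\tau(E)>0$, we may assume that all $E_n$ are nonzero. The natural trace-preserving embedding
\[
N\otimes\mathcal M\hookrightarrow\prod\nolimits_\omega(N\otimes\mathcal M_n)
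\]
maps $N\otimes\mathcal N$ into $\prod_\omega(N\otimes\mathcal N_n)$ and intertwines $\mathrm{id}\otimes\theta$ with $(\mathrm{id}\otimes\theta_n)$. By (F2) again, $\widehat P_1$ is represented by PVMs in the algebras $S_n\Mat_d(N\otimes\mathcal N_n)S_n$. Such a PVM is the same thing as a family of PVMs $(P^n_{v,c})_{c\in[3]}$, indexed by $v\in V(\Gamma_n)$, in the embeddable algebra
\[
A_n=S_n\Mat_d(N\otimes M_n)S_n.
\]
Thus $\widehat P_{1,c}$ is represented by the functions $(v,v')\mapsto P^n_{v,c}$. Applying $\theta_n$, we see that $\widehat P_{2,c}$ is represented by the functions $(v,v')\mapsto P^n_{v',c}$. Therefore
\[
\lim_\omega\df_{\rho_n}(P^n)=\sum_c\tau_A(\widehat P_{1,c}\widehat P_{2,c})\leq2\delta.
\]
Some $P^n$ then has defect less than $3\delta$, a contradiction.
\end{proof}

It remains to remove the weights.

\begin{lemma}\label{lem:unweight}
Given a graph $F$ and a rational distribution $\rho$ of full support on its edges, one can compute a graph $F'$ with a classical homomorphism $F'\to F$ and the following property. For every quantum function $Q'$ from $V(F')$ to $V(G)$, there is a quantum function $Q$ from $V(F)$ to $V(G)$, over the same algebra, with $\df_\rho(Q)\leq\df(Q')$.
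\end{lemma}

\begin{proof}
Choose positive integers $n_e$ such that $\rho(e)$ is proportional to $1/n_e$, and let $I=\prod_e[n_e]$. The graph $F'$ has vertex set $V(F)\times I$. Join $(x,i)$ to $(y,j)$ if $e=xy$ is an edge of $F$ and $i_e=j_e$. The first projection is a homomorphism to $F$. There are $|I|^2/n_e$ edges above $e$, so a uniformly random edge of $F'$ projects to $\rho$.

Choose $i^x\in I$ for every $x\in V(F)$ at random, with all coordinates uniform and independent, except that $i^x_e=i^y_e$ for each edge $e=xy$. For each such edge, the pair $(x,i^x),(y,i^y)$ is a uniformly random edge above $e$. So the quantum function $Q_{x,c}=Q'_{(x,i^x),c}$ has expected $\rho$-defect $\df(Q')$, and some choice does at least as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\varepsilon$ be given by Proposition~\ref{prop:robust} for $\delta=\delta_0/3$. Given a Turing machine, compute $(\Gamma,\rho)$ as in Theorem~\ref{thm:K3}(a), and let $F'$ be obtained from $(F_G(\Gamma),\widehat\rho)$ by Lemma~\ref{lem:unweight}.

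If the machine halts, compose $F'\to F_G(\Gamma)$ with the oracular homomorphism from Theorem~\ref{thm:transfer}(i). Conversely, suppose that $F'$ has a finite-dimensional quantum function of defect less than $\varepsilon$. By Lemma~\ref{lem:unweight} and Proposition~\ref{prop:robust}, $(\Gamma,\rho)$ has a quantum function of defect less than $\delta_0$ over an embeddable algebra. By (F2) it has a finite-dimensional one, so the machine halts.
\end{proof}

\section{A digraph that is hard only classically}\label{sec:digraph}

Homomorphisms over a tracial algebra are defined for digraphs as for graphs, with arcs in place of edges. We prove Theorem~\ref{thm:digraph} by encoding a Kochen--Specker configuration. Its failure to have a classical solution makes the digraph rigid enough to be hard, while its quantum solution satisfies every instance that passes a simple test.

\subsection{The construction}

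Cabello, Estebaranz, and Garc\'ia-Alcaine~\cite{CEG} found $18$ unit vectors in $\R^4$ and $9$ orthonormal bases formed from them, such that every vector lies in exactly two of the bases. Take a connected component of the vector--basis incidence graph that contains an odd number of bases. Let $\mathcal V$ be its set of vectors and $\mathcal B$ its set of bases. By parity, no map $\mathcal V\to\{0,1\}$ takes the value $1$ exactly once on every basis in $\mathcal B$.

Call the elements of $\mathcal V\cup\mathcal B$ \emph{sorts}. Assign them distinct \emph{levels} $0,2,4,\dots,\ell$, with the vectors first. Define sets $A_0,A_1,\dots,A_\ell$ as follows:
\begin{itemize}
\item if $i$ is the level of a vector $v$, then $A_i=\{(v,0),(v,1)\}$;
\item if $i$ is the level of a basis $\beta$, then $A_i=\{(\beta,w)\mid w\in\beta\}$;
\item if $i$ is odd, then $A_i$ is a single new element.
\end{itemize}
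The vertices of $D$ are the elements of these sets and further vertices $h_0,\dots,h_{\ell-1}$, where $h_i$ has level $i$. Its arcs are:
\begin{enumerate}
\item[(1)] all arcs from $A_i$ to $A_{i+1}$, for $0\leq i<\ell$;
\item[(2)] for $v,w\in\beta$, the arc $(v,1)\to(\beta,w)$ if $v=w$, and the arc $(v,0)\to(\beta,w)$ if $v\neq w$;
\item[(3)] for $i<j$, the arc $h_i\to h_j$ and all arcs from $A_i$ to $h_j$;
\item[(4)] for $i+2\leq j$, all arcs from $h_i$ to $A_j$.
\end{enumerate}
Every arc increases the level. So $D$ is acyclic and has no directed walk with more than $\ell$ arcs. A directed walk with $\ell$ arcs increases the level by exactly one at each step and ends in $A_\ell$. By (4), it contains no $h_i$. Hence these walks are precisely the sequences $a_0,\dots,a_\ell$ with $a_i\in A_i$.

\subsection{The quantum problem}

Let $X$ be a digraph with no directed walk of $\ell+1$ arcs. The \emph{depth} of a vertex is the largest number of arcs in a directed walk that ends at it. A vertex is \emph{pinned} if it lies on a directed walk with $\ell$ arcs. Its position on that walk, counted from $0$, is then its depth.

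\begin{lemma}\label{lem:digraph-quantum}
The following are equivalent for a digraph $X$.
\begin{enumerate}
\item[(a)] $X$ has a homomorphism to $D$ over some tracial algebra.
\item[(b)] $X$ has no directed walk with $\ell+1$ arcs, and, whenever $x\to y$ is an arc between pinned vertices of depths $i$ and $j$, there is an arc of $D$ from $A_i$ to $A_j$.
\item[(c)] $X$ has an oracular homomorphism to $D$ over $\Mat_4(\C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly (c) implies (a). Assume (a), and let $Q$ be the homomorphism. If $x\to y$ and $Q_{x,a}\neq0$, then $Q_{x,a}Q_{y,b}\neq0$ for some $b$. So $a\to b$ and $Q_{y,b}\neq0$. The same holds in the backward direction. Thus, if $Q_{x,a}\neq0$, every directed walk through $x$ gives a directed walk of the same length with $a$ in the position of $x$. It follows that $X$ has no directed walk with $\ell+1$ arcs, and that the PVM of a pinned vertex of depth $i$ is supported on $A_i$. For an arc $x\to y$, some product $Q_{x,a}Q_{y,b}$ is nonzero, and (b) follows.

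Assume (b). A vertex of depth $\ell$ is pinned, so we can send every unpinned vertex of depth $i$ deterministically to $h_i$. Let $x$ be pinned of depth $i$. If $i$ is odd, send $x$ deterministically to the element of $A_i$. If $i$ is the level of a vector $v$, put $Q_{x,(v,1)}=vv^\top$ and $Q_{x,(v,0)}=I-vv^\top$. If $i$ is the level of a basis $\beta$, put $Q_{x,(\beta,w)}=ww^\top$ for $w\in\beta$.

Consider an arc $x\to y$ between vertices of depths $i<j$. If $y$ is unpinned, the arc is respected by (3). If $y$ is pinned and $x$ is not, then $j\geq i+2$, since otherwise $x$ would lie on a walk with $\ell$ arcs. The arc is then respected by (4). If both are pinned and $j=i+1$, it is respected by (1). In all these cases one of the two PVMs is deterministic, so they commute.

In the remaining case, (b) shows that $i$ and $j$ are the levels of a vector $v$ and a basis $\beta\ni v$. Both PVMs are diagonal in $\beta$. Moreover, $vv^\top ww^\top=0$ for $w\in\beta\setminus\{v\}$, and $(I-vv^\top)vv^\top=0$. So the arc is respected by (2), and (c) holds.
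\end{proof}

Condition (b) can be checked in polynomial time. This proves the quantum half of Theorem~\ref{thm:digraph}.

\subsection{The classical problem}

\begin{lemma}\label{lem:digraph-classical}
Deciding whether a digraph has a classical homomorphism to $D$ is $\NP$-complete.
\end{lemma}

\begin{proof}
Membership in $\NP$ is clear. For hardness, a \emph{variable} of a sort with level $i$ is the vertex in position $i$ of a new directed path with $\ell$ arcs. Its possible images in $D$ are exactly the elements of $A_i$. We regard a variable of sort $v\in\mathcal V$ as a bit. Let $\beta=\{v_1,\dots,v_4\}$ be a basis, and let $x_1,\dots,x_4$ be variables of sorts $v_1,\dots,v_4$. By (2), adding arcs from these four variables to a new variable of sort $\beta$ expresses the constraint
\begin{equation}\label{eq:one-in-four}
x_1+x_2+x_3+x_4=1.
\end{equation}

We first define constants. For each $v\in\mathcal V$, take variables $x_{v,0}$ and $x_{v,1}$ of sort $v$. For each $\beta\in\mathcal B$ and $w\in\beta$, impose
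\[
x_{w,1}+\sum_{v\in\beta\setminus\{w\}}x_{v,0}=1.
\]
The assignment $x_{v,b}=b$ is a solution. In any solution,
\[
x_{w,1}-x_{w,0}=1-\sum_{v\in\beta}x_{v,0}\qquad(w\in\beta).
\]
The left side is therefore constant on each basis. By connectivity, it has the same value $\sigma\in\{-1,0,1\}$ for all $w\in\mathcal V$. If $\sigma=0$, then $v\mapsto x_{v,0}$ takes the value $1$ exactly once on every basis, which is impossible. If $\sigma=-1$, then every $x_{v,0}$ is $1$, and the right side is $-3$. Hence $\sigma=1$, and $x_{v,0}=0$ for all $v$.

Now fix one basis. Substituting these zero variables in two positions of~\eqref{eq:one-in-four} expresses negation between any two of its sorts. Two negations, through a third sort, copy a bit from one sort to another. Substituting zero in one position expresses that exactly one of three bits is $1$. This gives a polynomial-time reduction from positive 1-in-3-SAT, which is $\NP$-complete~\cite{Schaefer}.
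\end{proof}

Lemmas~\ref{lem:digraph-quantum} and~\ref{lem:digraph-classical} together prove Theorem~\ref{thm:digraph}.

\end{document}
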